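\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}
\newcommand\C{\mathbb{C}}
\newcommand\A{\mathcal{A}}
\newcommand\B{\mathcal{B}}
\newcommand\CC{\mathcal{C}}
\newcommand\G{\mathcal{G}}
\newcommand\HH{\mathcal{H}}
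\newcommand\TT{\mathcal{T}}
\newcommand\Gu{{\mathcal{G}^{(0)}}}
\newcommand\Gxx{{\mathcal{G}^x_x}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\Prim{\operatorname{Prim}}
\newcommand\Rad{\operatorname{Rad}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\ev{\mathrm{ev}}
\newcommand\eps{\varepsilon}
\newcommand\ee{\nopagebreak\mbox{\ }\hfill$\diamond$}

\begin{document}

\title{Ideals in reduced C$^*$-algebras of linear groups and their actions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Given a finitely generated linear group $\Gamma$, we show that every primitive ideal of $C^*_r(\Gamma)$ is induced from a finite dimensional representation of a virtually solvable subgroup, and that this representation can be chosen to satisfy Frobenius reciprocity for weak containment. We prove the same for groupoids and use it to: (a) describe the ideal lattice and the Jacobson topology of $C_0(X)\rtimes_r\Gamma$ for all actions on second countable spaces; (b) do likewise for amenable \'etale groupoids with nilpotent-by-polycyclic isotropy; (c) show that every ideal in the reduced C$^*$-algebra of a linear group is generated by its intersections with the C$^*$-algebras of virtually solvable subgroups.
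\end{abstract}

\maketitle

\section*{Introduction}

Christensen and Neshveyev~\cite{CN1} attach to an ideal $I$ in a C$^*$-algebra of an \'etale groupoid $\G$ its isotropy fibers $I_x$, which are ideals in C$^*$-algebras of the groups $\Gxx$. With their help they classify the maximal ideals and, for certain groupoids with essentially central isotropy, the primitive ones. In~\cite{CN2} they go on to describe the Jacobson topology for amenable groupoids whose isotropy groups have local polynomial growth.

These results, like the Effros--Hahn conjecture~\cite{Sau,GR,IW}, take the representation theory of the isotropy groups as given. When $\G$ is a group $\Gamma$ they say nothing. For nonamenable $\Gamma$, boundary theory decides when $C^*_r(\Gamma)$ is simple~\cite{KK,BKKO} and gives access to its maximal ideals~\cite{BK,BBLS}, and simplicity of groupoid algebras has recently been related to C$^*$-simplicity of the isotropy~\cite{BrK,Bol}. The remaining ideals are not described by this theory. We describe all of them for a large class of groups and groupoids. By a linear group we mean a subgroup of $\GL_n(k)$ for an arbitrary field $k$.

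\begin{customthm}{A}\label{thm:A}
Assume $\Gamma$ is a finitely generated linear group and $P\subset C^*_r(\Gamma)$ is a primitive ideal. Then there are a virtually solvable subgroup $H\subset\Gamma$ and a finite dimensional irreducible unitary representation $\sigma$ of $H$ such that $P=\ker\Ind^\Gamma_H\sigma$ and, for every ideal $I\subset C^*_r(\Gamma)$,
$$
I\subset P\quad\text{if and only if}\quad I\cap C^*(H)\subset\ker\sigma.
$$
\end{customthm}

Borrowing a word from the theory of $p$-adic groups~\cite{BuK}, we call a pair $(H,\sigma)$ with the last two properties a \emph{type} for $P$. If $\Gamma$ has trivial amenable radical, the trivial subgroup provides a type. This is the C$^*$-simplicity theorem for linear groups, due to Poznansky and to Breuillard--Kalantar--Kennedy--Ozawa~\cite{BKKO}, and it is an ingredient of our proof. At the other extreme, induction from characters for finitely generated torsion-free nilpotent groups goes back to Howe~\cite{Ho}. The closest work in between that we know is that of Austad and Raum~\cite{AR}, who use abelian normal subgroups and C$^*$-simplicity to show, for several classes of linear groups, that nonzero ideals meet the $\ell^1$-algebra.

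Types turn inclusions of ideals into a question about matrices. Let $\Gamma$ act on a space $X$. Consider the set $\TT$ of triples $t=(x,H,\sigma)$, where $x\in X$, $H\subset\Gamma_x$ is amenable and $\sigma$ is a finite dimensional irreducible representation of $H$ on a space $V_\sigma$. Denote by $I_t\subset C_0(X)\rtimes_r\Gamma$ the kernel of the representation induced from $t$, and put $I_\Omega:=\bigcap_{t\in\Omega}I_t$ for $\Omega\subset\TT$. Write $t\preceq\Omega$ if for every neighbourhood $U$ of $x$, finite set $F\subset H$ and $\eps>0$ there are $(y,K,\tau)\in\Omega$, $g\in\Gamma$ with $gy\in U$ and a linear map $T\colon V_\sigma\to V_\tau$ of Hilbert--Schmidt norm one such that
$$
\|\tau(g^{-1}hg)T-T\sigma(h)\|_2<\eps\quad\text{for all}\quad h\in F\cap gKg^{-1}.
$$
This is an approximate form of Mackey's intertwining criterion.

\begin{customthm}{B}\label{thm:B}
Assume a finitely generated linear group $\Gamma$ acts on a second countable locally compact space $X$. Then the primitive ideals of $C_0(X)\rtimes_r\Gamma$ are the ideals $I_t$, where $t=(x,H,\sigma)\in\TT$ and $(H,\sigma)$ is a type of $\Gamma_x$. For such $t$ and any $\Omega\subset\TT$, we have $I_\Omega\subset I_t$ if and only if $t\preceq\Omega$. The lattice of all ideals is anti-isomorphic to the lattice of the sets $\{t\in\TT:t\preceq\Omega\}$, $\Omega\subset\TT$.
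\end{customthm}

In particular, this describes the Jacobson topology. The same conclusions hold for hyperbolic groups, mapping class groups and $\operatorname{Out}(F_n)$, and also for amenable groupoids with nilpotent-by-polycyclic isotropy, see Section~\ref{sec:lattice}. The passage to amenable subgroups works in still greater generality.

\begin{customthm}{C}\label{thm:C}
Assume $\Gamma$ is a countable exact group such that every subgroup of $\Gamma$ is C$^*$-simple modulo its amenable radical; for example, $\Gamma$ is a countable linear group. Then every primitive ideal of $C^*_r(\Gamma)$ has a type $(H,\sigma)$ with $H$ amenable.
\end{customthm}

We introduce types in Section~\ref{sec:types} and prove Theorem~\ref{thm:C}, for groupoids, in Section~\ref{sec:amenable}. In Section~\ref{sec:solvable} we descend from amenable subgroups to finite dimensional representations. Section~\ref{sec:examples} shows that neither step is possible for all exact groups.

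\bigskip

\section{Preliminaries}

\subsection{Representations of groups}

Groups are discrete and, except in Corollary~\ref{cor:linear}, countable. Representations are unitary, and ideals are closed and two-sided. We write $\prec$ for weak containment and $\sim$ for weak equivalence. A representation is \emph{tempered} if it is weakly contained in the regular one, and its kernel is then taken in the reduced C$^*$-algebra. We identify states with positive definite functions and abbreviate ``unital completely positive'' to ucp.

Induction and restriction preserve weak containment and temperedness. If $H\subset\Gamma$ and $\varphi$ is a state on $C^*_r(H)$ with GNS-representation $\pi_\varphi$, then the extension of $\varphi$ by zero is a state on $C^*_r(\Gamma)$ with GNS-representation $\Ind^\Gamma_H\pi_\varphi$. So $\Ind^\Gamma_H\pi_\varphi\prec\rho$ exactly when this extension vanishes on $\ker\rho$. If $\Gamma$ is amenable, then $\pi\prec\Ind^\Gamma_H(\pi|_H)$ for all $\pi$. The following is well-known.

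\begin{lemma}\label{lem:normal}
Assume $\Gamma$ is amenable, $N\subset\Gamma$ is normal and $\pi$ is an irreducible representation of $\Gamma$. Then $\pi\prec\Ind^\Gamma_N\tau$ for some irreducible $\tau\prec\pi|_N$.
\end{lemma}

\bp
By irreducibility every nonzero $\Gamma$-invariant ideal of $\pi(C^*(N))$ acts nondegenerately, so two such ideals have nonzero product. Hence the nonempty invariant open subsets of the second countable Baire space $\Prim\pi(C^*(N))$ are dense, and there is a point $\ker\tau$ with dense orbit. Then $\pi|_N$ is weakly equivalent to the sum of the conjugates of $\tau$, so $\pi\prec\Ind(\pi|_N)\sim\Ind\tau$.
\ep

\subsection{Groupoids and isotropy fibers}\label{ssec:groupoids}

Throughout the paper $\G$ is a second countable Hausdorff locally compact \'etale groupoid that is \emph{either amenable or the transformation groupoid $X\rtimes\Gamma$ of a countable exact group $\Gamma$}. In both cases the completions $C^*_e(\Gxx)$ used in~\cite{CN1} coincide with $C^*_r(\Gxx)$, see~\cite{CN0}. We need the following facts from~\cite{CN1}.

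Restriction of functions extends to a completely positive contraction $\vartheta_x\colon C^*_r(\G)\to C^*_r(\Gxx)$. Its multiplicative domain contains $C_c(W)$ for every open bisection $W$ meeting $\Gxx$ (Lemmas~1.4 and~1.6 there). By Theorem~1.8,
\begin{equation}\label{eq:norm}
\|\vartheta_x(a)\|=\inf\{\|faf\|: f\in C_c(\Gu),\ 0\le f\le1,\ f(x)=1\}.
\end{equation}
A state that restricts to $\ev_x$ on $C_0(\Gu)$ factors through $\vartheta_x$ (Proposition~1.11, which needs no countability assumptions). Finally, for an ideal $I\subset C^*_r(\G)$, the \emph{isotropy fiber} $I_x:=\vartheta_x(I)$ is an ideal, and for every tempered representation $\theta$ of $\Gxx$ we have
\begin{equation}\label{eq:fiber}
I\subset\ker\Ind^\G_{\Gxx}\theta\quad\text{if and only if}\quad I_x\subset\ker\theta
\end{equation}
(Lemma~2.1 and Corollary~2.7). If $\theta$ is irreducible, then so is $\Ind^\G_{\Gxx}\theta$, see~\cite{IW0}.

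For a triple $t=(x,H,\sigma)$, with $\sigma$ a tempered representation of $H\subset\Gxx$, we put
$$
\Ind t:=\Ind^\G_{\Gxx}\Ind^{\Gxx}_H\sigma,\qquad I_t:=\ker\Ind t\subset C^*_r(\G).
$$

\subsection{Two properties of groups}

Denote by $\Rad(H)$ the amenable radical of a group $H$. We regard the trivial group as C$^*$-simple.

\begin{defn}
A group has \emph{property} (S) if $H/\Rad(H)$ is C$^*$-simple for each of its subgroups $H$. It has \emph{property} (N) if each of its amenable subgroups has a nilpotent normal subgroup with virtually polycyclic quotient.
\end{defn}

Both properties pass to subgroups. The next proposition collects known results.

\begin{prop}\label{prop:classes}
\begin{enumerate}
\item Countable linear groups are exact and have property {\rm(S)}.
\item Finitely generated linear groups have property {\rm(N)}.
\item A countable group whose amenable subgroups are virtually polycyclic has properties {\rm(S)} and~{\rm(N)}.
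\end{enumerate}
\end{prop}

\bp
(1) Exactness is proved in~\cite{GHW}. A linear group with trivial amenable radical is C$^*$-simple \cite[Theorem~1.6]{BKKO}, and the quotient of a linear group by a Zariski closed normal subgroup is linear \cite[Theorem~6.4]{W}. So, given $H\subset\GL_n(k)$ with $k$ algebraically closed, it suffices to show that the Zariski closure $L$ of $R:=\Rad(H)$ in $H$ is amenable.

In characteristic zero $R$, and hence $L$, is virtually solvable by \cite[Theorem~1]{T}. In characteristic $p$ the group $R$ has a solvable normal subgroup $S$ with locally finite quotient \cite[Theorem~2]{T}. Dividing the algebraic group $\bar R$ by $\bar S$, we may assume that $R$ is locally finite. The groups $R$ and $L$ have the same invariant subspaces, and passing to composition factors kills only a unipotent subgroup, so we may also assume that $R$ is irreducible. The traces of its elements lie in $\bar{\mathbb F}_p$. By nondegeneracy of the trace form, the $\bar{\mathbb F}_p$-span of $R$ then has dimension $n^2$. Conjugation on this span maps $L$ into the locally finite group $\GL_{n^2}(\bar{\mathbb F}_p)$, and the kernel consists of scalars. Hence $L$ is amenable.

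(2) Let $H\subset\GL_n(A)$ be amenable, where $A$ is a finitely generated domain with fraction field $k$. Then $H$ is virtually solvable by~\cite{T}; in characteristic $p$ one uses Theorem~2(iii) there and the fact that a finite extension of $k$ has only finitely many elements algebraic over $\mathbb F_p$. Hence a finite index normal subgroup $H_1\subset H$ is triangular over a finite extension $k_1$ of $k$. The diagonal entries are units of the integral closure of $A$ in $k_1$, and these units form a finitely generated group \cite[Chapter~2]{La}. The unipotent elements of $H_1$ form the required subgroup.

(3) Property (N) is clear. The group $H/\Rad(H)$ has trivial amenable radical and only countably many amenable subgroups, so it is C$^*$-simple by \cite[Theorem~1.7]{BKKO}.
\ep

Hyperbolic groups, mapping class groups of compact orientable surfaces and $\operatorname{Out}(F_n)$ are exact~\cite{BO,Ki,BGH}. They are covered by (3), since their amenable subgroups are finitely generated and virtually abelian, see~\cite{McC,BFH} for the last two cases.

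\bigskip

\section{Types}\label{sec:types}

\begin{defn}
A \emph{type} of a group $\Gamma$ is a pair $(H,\sigma)$ consisting of a subgroup $H$ and an irreducible tempered representation $\sigma$ of $H$ such that, for every tempered representation $\rho$ of $\Gamma$,
\begin{equation}\label{eq:type}
\sigma\prec\rho|_H\quad\text{implies}\quad\Ind^\Gamma_H\sigma\prec\rho.
\end{equation}
It is a type \emph{for} a representation $\pi$, or for the ideal $\ker\pi$, if in addition $\Ind^\Gamma_H\sigma\sim\pi$.
\end{defn}

The converse of~\eqref{eq:type} always holds, so this agrees with the terminology of the introduction.

\begin{lemma}\label{lem:transitive}
Assume $(H,\sigma)$ is a type for a representation $\pi$ of $\Gamma$. Then $\ker\pi$ is primitive, and every type $(K,\tau)$ of $H$ for $\sigma$ is a type of $\Gamma$ for $\pi$.
\end{lemma}

\bp
If $\pi\prec\rho_1\oplus\rho_2$ with $\rho_i$ tempered, then $\sigma\prec\rho_i|_H$ for some $i$ by irreducibility, so $\pi\prec\rho_i$. Thus $\ker\pi$ is prime, hence primitive by separability. If $\tau\prec\rho|_K$, then $\sigma\sim\Ind^H_K\tau\prec\rho|_H$, and therefore $\Ind^\Gamma_K\tau\sim\Ind^\Gamma_H\sigma\prec\rho$.
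\ep

C$^*$-simplicity enters only through the next lemma. Its proof follows the boundary arguments of \cite[Section~7]{BKKO} and~\cite{BK}.

\begin{lemma}\label{lem:boundary}
Assume $N\subset\Gamma$ is normal, $\Gamma/N$ is C$^*$-simple and $\sigma$ is an irreducible tempered representation of $N$ with $\Gamma$-invariant kernel. Then $(N,\sigma)$ is a type of $\Gamma$.
\end{lemma}

\bp
The action of $\Gamma/N$ on its Furstenberg boundary $B$ is strongly proximal and, by~\cite{KK,BKKO}, free. Assume $\sigma\prec\rho|_N$ and fix a vector state $\varphi$ of $\sigma$. Applying Arveson's theorem twice, we extend $\sigma$ to a ucp map $\Phi$ on $C(B)\rtimes_r\Gamma$ that vanishes on $\ker\rho\subset C^*_r(\Gamma)$. The algebra $C(B)$ commutes with $N$, which lies in the multiplicative domain of $\Phi$. So $\Phi|_{C(B)}$ is scalar valued, and is given by a probability measure $\nu$.

For $g\in\Gamma$ we have $\sigma\circ\Ad g\sim\sigma$, so there is a state $\omega_g$ on the algebra of all bounded operators on the space of $\sigma$ with $\omega_g\circ\sigma\circ\Ad g=\varphi$. The state $\omega_g\circ\Phi\circ\Ad g$ vanishes on $\ker\rho$, extends $\varphi$ and restricts to $g^{-1}\nu$ on $C(B)$. By strong proximality some limit $\psi$ of such states restricts to a point-evaluation on $C(B)$. The stabilizer of every point is $N$, so $\psi$ vanishes on $\Gamma\setminus N$. Thus the extension of $\varphi$ by zero vanishes on $\ker\rho$.
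\ep

\bigskip

\section{Reduction to amenable subgroups}\label{sec:amenable}

In this section we prove the following result. By Proposition~\ref{prop:classes}(1) it contains Theorem~\ref{thm:C}.

\begin{thm}\label{thm:amenable}
Assume $\G$ is as in Section~\ref{ssec:groupoids} and its isotropy groups have property {\rm(S)}. Then every primitive ideal of $C^*_r(\G)$ equals $I_{(x,H,\sigma)}$ for some $x\in\Gu$ and some type $(H,\sigma)$ of $\Gxx$ with $H$ amenable.
\end{thm}

If $\G$ is amenable, then so are its isotropy groups, and every primitive ideal is induced from an irreducible representation of one of them~\cite{IW}. We can then take $H=\Gxx$. So let $\G=X\rtimes\Gamma$ with $\Gamma$ exact, and fix an irreducible representation $\pi$ of $C_0(X)\rtimes_r\Gamma$ on a separable space $\HH$. The plan is to decompose $\pi$ over the amenable radicals of the stabilizers. This shrinks the stabilizers and may enlarge their radicals, so we repeat it transfinitely until nothing changes. We use direct integrals as in \cite[Part~II]{D}.

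\smallskip

By a \emph{system} we mean an abelian von Neumann algebra $\A\subset B(\HH)$ normalized by $\pi(\Gamma)$. We can write $\A=L^\infty(Y,\mu)$ for a standard Borel $\Gamma$-space $Y$ with quasi-invariant measure, and $\HH=\int^\oplus\HH_y\,d\mu(y)$. The representation of $\Gamma$ is then given by a cocycle of unitaries $\HH_y\to\HH_{gy}$, which restricts to representations $\pi_y$ of the stabilizers $\Gamma_y$. Put $R_y:=\Rad(\Gamma_y)$. An element $g\in\Gamma_y$ lies in $R_y$ if and only if every finite set of its $\Gamma_y$-conjugates generates an amenable group. Hence $\{y:g\in R_y\}$ is Borel and defines a projection $q_g\in\A$. We have $h(q_g)=q_{hgh^{-1}}$, and $q_g\pi(g)$ commutes with $\A$. Put
$$
M(\A):=\big(\A\cup\{q_g\pi(g):g\in\Gamma\}\big)''=\int^\oplus\pi_y(R_y)''\,d\mu(y).
$$
The center of $M(\A)$ is a system containing $\A$.

Let $D$ be the algebraic crossed product of $\A$ by $\Gamma$, with canonical unitaries $u_g$. It acts on $\HH$ by a representation that we still denote by $\pi$. Consider also its representation
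$$
\Pi:=\int^\oplus\Ind^\Gamma_{R_y}(\pi_y|_{R_y})\,d\mu(y),
$$
in which $f\in\A$ acts on the summand over a coset $gR_y$ by $f(gy)$. The compression of $\Pi$ to the subspace $\HH$ lying over the trivial cosets is $\pi\circ E$, where $E(fu_g):=fq_gu_g$. Note that $E(D)$ is a $*$-subalgebra of $D$.

Since $\Gamma$ is exact, it acts amenably on a compact metrizable space $Z$ \cite[Theorem~5.1.7]{BO}. We call $\A$ \emph{tame} if there is an equivariant ucp map from $C(Z)$ into the commutant $\A'$. This way of exploiting exactness is borrowed from work on commutant amenability~\cite{BEW}. Part (2) of the next proposition is a form of Sauvageot's half of the Effros--Hahn conjecture~\cite{Sau}.

\begin{prop}\label{prop:tame}
Assume $\A$ is a tame system. Then:
\begin{enumerate}
\item the center of $M(\A)$ is tame;
\item $\|\pi(d)\|\le\|\Pi(d)\|$ for all $d\in D$.
\end{enumerate}
\end{prop}

We will use that, by \cite[Th\'eor\`eme~3.3]{AD}, the following conditions on an action of $\Gamma$ on an abelian von Neumann algebra $\B$ are equivalent, in which case the action is called amenable:
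\begin{enumerate}
\item[(a)] there is a conditional expectation $\ell^\infty(\Gamma,\B)\to\B$ that is equivariant for the action $(gf)(t)=g(f(g^{-1}t))$;
\item[(b)] there is a net of finitely supported maps $\xi\colon\Gamma\to\B_+$ with $\sum_t\xi(t)^2\le1$ such that $\sum_t\xi(t)g(\xi(g^{-1}t))\to1$ ultraweakly for all $g$.
\end{enumerate}

Take the Stinespring dilation $\tilde\HH\supset\HH$ of an equivariant ucp map $C(Z)\to\A'$. It is a separated completion of $C(Z)\otimes\HH$. It carries the diagonal representation $\tilde\pi$ of $\Gamma$ and a normal representation of $\A$ on the second factor, and these extend the representations on $\HH$. The algebras $C(Z)$ and $\A$ generate an abelian von Neumann algebra $\B$ on $\tilde\HH$. The action on $\B$ satisfies (b), because the action on $Z$ is amenable. Let
$$
\CC:=\{b\in\B: q_g\,g(b)=q_gb\ \text{for all}\ g\in\Gamma\}.
$$
This is a $\Gamma$-invariant von Neumann algebra containing $\A$. It consists of the elements of $\B$ that commute with all the operators $q_g\tilde\pi(g)$.

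\begin{lemma}\label{lem:C}
The action of $\Gamma$ on $\CC$ is amenable.
\end{lemma}

\bp
For every amenable subgroup $R\subset\Gamma$ choose a left F{\o}lner sequence $F_n(R)\subset R$. This can be done in a Borel way, by taking the first suitable set in an enumeration of the finite subsets of $\Gamma$. Let $e_{n,t,F}\in\A$ be the projection defined by $\{y:F_n(t^{-1}R_yt)=F\}$, and put
$$
(Q_nf)(t):=\sum_Fe_{n,t,F}\,\frac1{|F|}\sum_{r\in F}f(tr),\qquad f\in\ell^\infty(\Gamma,\CC).
$$
The maps $Q_n$ on $\ell^\infty(\Gamma,\CC)$ are ucp and $\CC$-linear. They are equivariant, since $g(e_{n,t,F})=e_{n,gt,F}$. If $g\in R_y$, then the sets $F$ used at $y$ for $t$ and for $g^{-1}t$ coincide, and $g^{-1}tr=t(t^{-1}g^{-1}t)r$ with $t^{-1}g^{-1}t\in t^{-1}R_yt$. By the F{\o}lner property, a point-ultraweak cluster point $Q$ of $(Q_n)_n$ therefore satisfies $q_g(Qf)(g^{-1}t)=q_g(Qf)(t)$. As $Qf$ takes values in $\CC$, this means that $q_g\,g(Qf)=q_gQf$.

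If $P\colon\ell^\infty(\Gamma,\B)\to\B$ is as in (a), it follows that $q_g\,g(PQf)=q_gPQf$. So $PQ$ is an equivariant conditional expectation $\ell^\infty(\Gamma,\CC)\to\CC$.
\ep

\bp[Proof of Proposition~\ref{prop:tame}]
(1) An orbit in $Z$ defines an equivariant unital homomorphism $C(Z)\to\ell^\infty(\Gamma)$. Compose it with $PQ$ and compress to $\HH$. Since $\HH$ reduces $\A$ and $\tilde\pi(\Gamma)$, we get an equivariant ucp map into $M(\A)'$.

(2) Every $b\in\CC$ defines a bounded $E(D)$-module map $\HH\to\tilde\HH$. Hence, as an $E(D)$-module, the $\Gamma$-invariant space $\overline{\CC\HH}$ embeds isometrically into a multiple of $\HH$. It follows that for any finitely many vectors $\zeta_t\in\overline{\CC\HH}$, $t\in\Gamma$, the formula
$$
\omega(d):=\sum_{s,t}\big(\tilde\pi(E(u_s^*du_t))\zeta_t,\zeta_s\big)
$$
defines a positive vector functional of a multiple of $\Pi$, namely, the one given by $\sum_t\Pi(u_t)\zeta_t$.

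Take a unit vector $\zeta\in\HH$ and, by Lemma~\ref{lem:C}, a map $\xi\colon\Gamma\to\CC_+$ from a net as in (b). With the convention $0/0=0$, put
$$
a(t):=\xi(t)^2\Big(\sum_sq_{st^{-1}}\xi(s)^2\Big)^{-1/2}\in\CC,\qquad\zeta_t:=\tilde\pi(t)^*a(t)\zeta.
$$
Note that $0\le a(t)\le\xi(t)$. As $E(u_s^*fu_gu_t)=u_s^*fq_{gts^{-1}}u_gu_t$, we get
$$
\omega(fu_g)=(f\kappa(g)\pi(g)\zeta,\zeta),\quad\text{where}\quad\kappa(g):=\sum_{s,t}q_{gts^{-1}}\,a(s)\,g(a(t)).
$$
View the elements of $\CC$ as functions on a measure space over $Y$. At a point over $y$, the last sum runs over the pairs with $R_ys=R_ygt$. Grouping its terms by this coset, we find
$$
\kappa(g)=\sum_{C\in R_y\backslash\Gamma}\Big(\sum_{s\in C}\xi(s)^2\Big)^{1/2}\Big(\sum_{s\in C}g(\xi(g^{-1}s))^2\Big)^{1/2}.
$$
The Cauchy--Schwarz inequality gives $\sum_s\xi(s)g(\xi(g^{-1}s))\le\kappa(g)\le1$. Hence $\omega(1)\le1$, and along the net we have $\omega(d)\to(\pi(d)\zeta,\zeta)$ for all $d\in D$. Applied to $d^*d$, this proves (2).
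\ep

Now define an increasing family of systems $\A_\alpha$, indexed by ordinals, and write $M_\alpha:=M(\A_\alpha)$. Let $\A_0:=\pi(C_0(X))''$, let $\A_{\alpha+1}$ be the center of $M_\alpha$, and at a limit ordinal take the von Neumann algebra generated by the previous systems. Since $\HH$ is separable, $\A_{\delta+1}=\A_\delta$ for a countable ordinal $\delta$.

\begin{lemma}\label{lem:tower}
Every $\A_\alpha$ is tame. If $\alpha\le\beta$, then $\A_\beta$ commutes with $M_\alpha$.
\end{lemma}

\bp
Let $X^+$ be $X$ with a point at infinity added. Extend $\pi$ to a representation of $C(X^+)\rtimes_r\Gamma$, and then to a ucp map on $C(X^+\times Z)\rtimes_r\Gamma$. Its multiplicative domain contains $\Gamma$ and $C_0(X)$, so its restriction to $C(Z)$ shows that $\A_0$ is tame. Tameness passes to successors by Proposition~\ref{prop:tame}(1), and to limits by point-ultraweak compactness of the set of equivariant ucp maps $C(Z)\to B(\HH)$.

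Observe next that if a system $L^\infty(Y')\supset\A=L^\infty(Y)$ commutes with $M(\A)$, then for almost every $y'\in Y'$, with image $y\in Y$, we have $R_y\subset\Gamma_{y'}\subset\Gamma_y$. Hence
\begin{equation}\label{eq:increase}
R_y\subset R_{y'},
\end{equation}
and so $M(\A)\subset M(L^\infty(Y'))$. The second statement now follows by induction on $\beta$. If it holds for $\beta$, then $M_\alpha\subset M_\beta$ commutes with $\A_{\beta+1}$, and the limit case is immediate.
\ep

From now on $Y$, $\pi_y$, $R_y$, $q_g$ and $\Pi$ refer to $\A=\A_\delta$. For $\alpha\le\delta$ write $\A_\alpha=L^\infty(Y_\alpha)$, with $Y_0=X$ and equivariant Borel maps $p_\alpha\colon Y\to Y_\alpha$. Let $\Gamma^\alpha_y$ be the stabilizer of $p_\alpha(y)$ and $R^\alpha_y:=\Rad(\Gamma^\alpha_y)$. After removing an invariant null set, we may assume that for all $y$:
\begin{enumerate}
\item[-] the groups $\Gamma^\alpha_y$ decrease, and $\Gamma^\beta_y=\bigcap_{\alpha<\beta}\Gamma^\alpha_y$ for limit ordinals $\beta$;
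\item[-] $R^\alpha_y\subset R_y$, by~\eqref{eq:increase};
\item[-] $\pi_y|_{R_y}$ is a factor representation, since $\A$ is the center of $M(\A)$.
\end{enumerate}
A factor representation of a separable C$^*$-algebra has primitive kernel, so we can choose irreducible representations $\sigma_y\sim\pi_y|_{R_y}$.

\begin{lemma}\label{lem:is-type}
For almost every $y$, the pair $(R_y,\sigma_y)$ is a type of the stabilizer $\Gamma^0_y$ of $p_0(y)\in X$.
\end{lemma}

\bp
We first claim that for almost every $y$, all $\alpha<\delta$ and all $g\in\Gamma^\alpha_y\setminus\Gamma^{\alpha+1}_y$, the representations $\pi_y$ and $\pi_y\circ\Ad g^{-1}$ of $R^\alpha_y$ are disjoint.

Fix $\alpha$ and a countable algebra of Borel sets separating the points of $Y_{\alpha+1}$. For each set $B$ in it we have $1_B\in M_\alpha$. By Kaplansky's density theorem, $1_B$ is the strong limit of a bounded sequence from the $*$-algebra generated by the defining generators of $M_\alpha$. These operators are decomposable over $Y$, with fibers $\pi_y(a_n)$, where $a_n\in\C R^\alpha_y$ depends only on $p_\alpha(y)$. After passing to a subsequence, $\pi_y(a_n)\to1_B(p_{\alpha+1}(y))$ strongly for all $y$ outside an invariant null set. Remove these null sets for all $B$ and $\alpha$. Given $y$ and $g$ as above, choose $B$ containing $p_{\alpha+1}(y)$ but not $p_{\alpha+1}(gy)$. As $p_\alpha(gy)=p_\alpha(y)$, the same sequence $(a_n)_n$ satisfies $\pi_y(a_n)\to1$ and $\pi_{gy}(a_n)\to0$. Since $\pi_{gy}$ is unitarily equivalent to $\pi_y\circ\Ad g^{-1}$, the claim follows.

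Fix such a point $y$. Assume $\rho$ is a tempered representation of $\Gamma^0_y$ with $\sigma_y\prec\rho|_{R_y}$. Extend $\pi_y|_{R_y}$ to a ucp map $\Phi\colon C^*_r(\Gamma^0_y)\to B(\HH_y)$ vanishing on $\ker\rho$. Every $g\in\Gamma^0_y\setminus\Gamma_y$ lies in $\Gamma^\alpha_y\setminus\Gamma^{\alpha+1}_y$ for some $\alpha$. Then
$$
\pi_y(r)\Phi(g)=\Phi(rg)=\Phi(g)\pi_y(g^{-1}rg)\quad\text{for all}\quad r\in R^\alpha_y,
$$
so $\Phi(g)=0$ by the claim. Compose $\Phi$ with a vector state, restrict to $\Gamma_y$, and let $\theta$ be the corresponding GNS-representation. It is tempered, and we have just shown that $\Ind^{\Gamma^0_y}_{\Gamma_y}\theta\prec\rho$.

The restriction $\theta|_{R_y}$ contains a nonzero subrepresentation of the factor representation $\pi_y|_{R_y}$, so it weakly contains $\sigma_y$. The kernel of $\sigma_y$ is $\Gamma_y$-invariant, and $\Gamma_y/R_y$ is C$^*$-simple by property (S). Lemma~\ref{lem:boundary} gives $\Ind^{\Gamma_y}_{R_y}\sigma_y\prec\theta$, and induction in stages finishes the proof.
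\ep

\bp[Proof of Theorem~\ref{thm:amenable}]
Put $I:=\ker\pi$ and $t_y:=(p_0(y),R_y,\sigma_y)$. It remains to show that $I_{t_y}=I$ for almost every $y$.

For $d\in C_c(\G)$, the function $y\mapsto\|(\Ind t_y)(d)\|$ is the norm function of the decomposable operator $\Pi(d)$. It is $\Gamma$-invariant, and $\mu$ is ergodic because $\pi$ is irreducible. So almost everywhere it equals $\|\Pi(d)\|$, which dominates $\|\pi(d)\|$ by Lemma~\ref{lem:tower} and Proposition~\ref{prop:tame}(2). By separability, $I_{t_y}\subset I$ for almost every $y$.

Conversely, take $a\in\C\Gamma$ and $f\in C_0(X)$. The compression of $\pi(faf)$ by $\prod_{a(g)\ne0}q_g$ is decomposable, with fibers $f(p_0(y))^2\pi_y(a)$. By separability it follows that, for almost every $y$ and $x=p_0(y)$,
$$
|f(x)|^2\|\sigma_y(a)\|\le\|\pi(faf)\|\quad\text{for all}\quad a\in\C R_y,\ f\in C_0(X).
$$
For $b\in I$ the right hand side is at most $\|f(a-b)f\|$, so~\eqref{eq:norm} gives $\|\sigma_y(a)\|\le\|a-\vartheta_x(b)\|$. Therefore $I_x\cap C^*(R_y)\subset\ker\sigma_y$. By Lemma~\ref{lem:is-type} we get $I_x\subset\ker\Ind^{\Gamma_x}_{R_y}\sigma_y$, that is, $I\subset I_{t_y}$ by~\eqref{eq:fiber}.
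\ep

\bigskip

\section{Nilpotent-by-polycyclic groups}\label{sec:solvable}

By the \emph{projective image} of a group in a representation we mean its image in the unitary group modulo scalars. An irreducible representation with finite projective image is finite dimensional.

\begin{thm}\label{thm:solvable}
Assume $H$ is a countable group that has a nilpotent normal subgroup with virtually polycyclic quotient. Then every irreducible representation of $H$ has a type $(K,\sigma)$ such that $\sigma$ has finite projective image.
\end{thm}

We will reach this type in finitely many steps, composing them by Lemma~\ref{lem:transitive}. If $(K,\sigma)$ is a type for $\pi$, then $\sigma\prec\pi|_K$. So an element of $K$ that acts as a scalar in $\pi$ acts as the same scalar in $\sigma$. The first kind of step is the usual Mackey analysis.

\begin{lemma}\label{lem:abelian}
Assume $\pi$ is an irreducible representation of an amenable group $H$ and $N\subset H$ is a normal subgroup with $\pi(N)$ abelian. Then $\pi$ has a type $(H_\chi,\sigma)$, where $H_\chi\supset N$ is the stabilizer of a homomorphism $\chi\colon N\to\mathbb T$ and $\sigma|_N=\chi(\cdot)1$.
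\end{lemma}

\bp
Let $X:=\operatorname{Hom}(N,\mathbb T)$. The representations $\pi|_N$ and $\pi$ define an irreducible representation of $C(X)\rtimes H$. By~\cite{IW} its kernel is induced from an irreducible representation $\sigma$ of some stabilizer $H_\chi$. In particular, $\pi\sim\Ind^H_{H_\chi}\sigma$. For $n\in N$ this kernel contains $\hat n-u_n$, where $\hat n\in C(X)$ is evaluation at $n$. Hence $\sigma(n)=\chi(n)1$.

If $\sigma\prec\rho|_{H_\chi}$, extend a vector state of $\sigma$ to a state $\varphi$ on $C^*(H)$ vanishing on $\ker\rho$. As $N$ lies in its multiplicative domain, $\chi(n)\varphi(h)=\varphi(nh)=\varphi(h)\chi(h^{-1}nh)$. So $\varphi$ vanishes outside $H_\chi$, and $\Ind\sigma\prec\rho$.
\ep

This step makes no progress on a normal subgroup of Heisenberg type. For those we use an analytic version of the centralizer arguments behind Zalesskii's intersection theorem for group rings, cf.~\cite[Chapter~9]{P}. We write $[g,h]=ghg^{-1}h^{-1}$.

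\begin{lemma}\label{lem:Heisenberg}
Assume $H$ is amenable, $Z\subset N$ are normal subgroups, $N/Z$ is abelian and $H/N$ is virtually polycyclic. Assume $\pi$ is an irreducible representation of $H$ such that $\pi|_Z=\chi(\cdot)1$ and the pairing $(n,m)\mapsto\chi([n,m])$ on $N/Z$ is nondegenerate. Then $\pi$ has a type $(K,\sigma)$ such that $Z$ is a finite index subgroup of $K\cap N$.
\end{lemma}

\bp
The group $\ker\chi$ is normal in $H$, so it acts trivially in the GNS-representation of every state extending $\chi$. It follows that a type for $\pi$ of $H/\ker\chi$ pulls back to a type of $H$. We may thus assume that $\chi$ is injective. Then $Z$ is central in $H$.

The elements of $H$ that centralize some finite index subgroup of $N$ form a normal subgroup $C$. Put $H_0:=NC$. Since $H_0/N$ is finitely generated, $H_0$ is generated by $N$ and finitely many elements $h_i\in C$. Let $N_1\supset Z$ be their common centralizer in $N$. It is a normal subgroup of $N$ of finite index. Let $K$ be the centralizer of $N_1$ in $H$. Then $h_i\in K\subset C$ and $N$ normalizes $K$, so $H_0=NK$ and $K$ is normal in $H_0$. The pairing embeds $(K\cap N)/Z$ into the dual of $N/N_1$, so this group is finite.

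We claim that every state $\varphi$ on $C^*(H)$ that extends $\chi$ and is invariant under conjugation by $N_1$ vanishes outside $K$. Indeed, we have
\begin{equation}\label{eq:invariance}
\varphi(h)=\varphi([n,h]h)\quad\text{for all}\quad n\in N_1,\ h\in H.
\end{equation}
Hence $\varphi(h)=0$ whenever $[n,h]\in Z\setminus\{e\}$ for some $n\in N_1$. This applies to every $h\in H_0\setminus K$, because $[n,mk]=[n,m]\in Z$ for $m\in N$ and $k\in K$.

Now suppose that $h\notin H_0$ and $\varphi(h)\ne0$. The map $n\mapsto[n,h]Z$ is a homomorphism $N_1\to N/Z$. By what we have just seen, its kernel centralizes $h$. As $h\notin C$, its image is infinite. So we can choose $n_1,n_2,\ldots\in N_1$ such that the elements $m_j:=[n_j,h]$ lie in distinct cosets of $K\cap N$. Since $\varphi$ vanishes on $N\setminus K$, the vectors $\pi_\varphi(m_j)^*\xi_\varphi$ in the GNS-space are orthonormal. By~\eqref{eq:invariance} the vector $\pi_\varphi(h)\xi_\varphi$ has inner product $\varphi(h)$ with each of them. This contradicts Bessel's inequality and proves the claim.

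Applying Lemma~\ref{lem:normal} to $H_0\subset H$ and then to $K\subset H_0$, we find an irreducible $\sigma\prec\pi|_K$ with $\pi\prec\Ind^H_K\sigma$. Assume $\sigma\prec\rho|_K$. The states on $C^*(H)$ that vanish on $\ker\rho$ and extend a fixed vector state of $\sigma$ form a nonempty compact convex set. The amenable group $N_1$ acts on this set by conjugation, as it centralizes $K$. By the claim, a fixed point is the extension by zero. So $\Ind^H_K\sigma\prec\rho$, and $(K,\sigma)$ is a type. Taking $\rho=\pi$ we see that it is a type for $\pi$.
\ep

\begin{lemma}\label{lem:nilpotent}
Assume $\pi$ is an irreducible representation of an amenable group $H$, $N\subset H$ is normal, $\pi(N)$ is nilpotent and $H/N$ is virtually polycyclic. Then $\pi$ has a type $(K,\sigma)$ such that $K\cap N$ has finite projective image in $\sigma$.
\end{lemma}

\bp
Let $N=\gamma_1N\supset\gamma_2N\supset\dots$ be the lower central series. We use induction on the smallest $c\ge0$ such that $\pi(\gamma_{c+1}N)$ consists of scalars. For $c=0$ take $(H,\pi)$.

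If $c=1$, let $Z\subset N$ be the preimage of the center of $\pi(N)$. Lemma~\ref{lem:abelian} applied to $Z$ gives a type $(H_\chi,\pi')$. On $[N,N]\subset Z$ we have $\pi=\chi(\cdot)1$. Therefore $N\subset H_\chi$ and the commutator pairing on $N/Z$ is nondegenerate, so Lemma~\ref{lem:Heisenberg} applies to $\pi'$.

If $c\ge2$, then $[\gamma_cN,\gamma_cN]\subset\gamma_{c+2}N$ acts trivially. Lemma~\ref{lem:abelian} gives a type $(H',\pi')$ in which $\gamma_cN$ acts by scalars, and the induction hypothesis applies to $\pi'$ and $H'\cap N$.
\ep

\bp[Proof of Theorem~\ref{thm:solvable}]
By Lemma~\ref{lem:nilpotent}, a given irreducible representation has a type $(K,\sigma)$ whose projective image $\bar K$ is finite-by-(virtually polycyclic), hence virtually polycyclic. Among such types choose one for which $\bar K$ has the smallest Hirsch length.

Suppose $\bar K$ is infinite. Then it has an infinite abelian normal subgroup. Let $N\subset K$ be its preimage, so that $\sigma(N)$ is nilpotent. Lemma~\ref{lem:nilpotent} gives a type $(K',\sigma')$ for $\sigma$ whose projective image has a finite normal subgroup with quotient a subquotient of $K/N$. It has smaller Hirsch length than $\bar K$, which is a contradiction.
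\ep

Combining Theorems~\ref{thm:amenable} and~\ref{thm:solvable} with Proposition~\ref{prop:classes} and Lemma~\ref{lem:transitive}, we obtain Theorem~\ref{thm:A}. It has the following consequence for linear groups of any cardinality.

\begin{cor}\label{cor:linear}
Assume $\Gamma$ is a linear group and $\pi$, $\rho$ are tempered representations of $\Gamma$. Then $\pi\prec\rho$ if and only if, for every virtually solvable subgroup $H\subset\Gamma$, every finite dimensional irreducible representation weakly contained in $\pi|_H$ is weakly contained in $\rho|_H$. In particular, every ideal $I\subset C^*_r(\Gamma)$ is generated by the intersections $I\cap C^*(H)$ with $H$ virtually solvable.
\end{cor}

\bp
Weak containment can be checked on finitely generated subgroups, so we may assume that $\Gamma$ is finitely generated. Let $P\supset\ker\pi$ be a primitive ideal, with a type $(H,\sigma)$ as in Theorem~\ref{thm:A}. Then $\sigma\prec\pi|_H$. If the condition holds, we get $\sigma\prec\rho|_H$ and hence $\ker\rho\subset P$. Thus $\pi\prec\rho$. The converse is obvious. For the last statement, note that $I$ and the ideal generated by the intersections meet each $C^*(H)$ in the same set.
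\ep

\bigskip

\section{The lattice of ideals and the Jacobson topology}\label{sec:lattice}

Let $\G$ be as in Section~\ref{ssec:groupoids}. Denote by $\TT$ the set of triples $t=(x,H,\sigma)$, where $H\subset\Gxx$ is amenable and $\sigma$ is a finite dimensional irreducible representation of $H$, taken up to unitary equivalence. The groupoid acts on $\TT$ by conjugation. For $\Omega\subset\TT$, put $I_\Omega:=\bigcap_{t\in\Omega}I_t$.

\begin{defn}
Given $t=(x,H,\sigma)\in\TT$, choose open bisections $W_h\ni h$ for $h\in H$. We write $t\preceq\Omega$ if, for every neighbourhood $U$ of $x$, finite set $F\subset H$ and $\eps>0$, there are a conjugate $(y,K,\tau)$ of an element of $\Omega$ with $y\in U$ and a linear map $T\colon V_\sigma\to V_\tau$ such that $\|T\|_2=1$ and
$$
\|\tau(k)T-T\sigma(h)\|_2<\eps\quad\text{whenever}\quad h\in F,\ k\in W_h\cap K.
$$
\end{defn}

The choice of bisections does not matter, since two open bisections containing $h$ agree over a neighbourhood of $x$. For transformation groupoids we recover the relation from the introduction. So by Proposition~\ref{prop:classes} the following result contains Theorem~\ref{thm:B}.

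\begin{thm}\label{thm:lattice}
Assume $\G$ is as in Section~\ref{ssec:groupoids} and its isotropy groups have properties {\rm(S)} and {\rm(N)}. Let $\TT_0$ be the set of $(x,H,\sigma)\in\TT$ such that $(H,\sigma)$ is a type of $\Gxx$. Then:
\begin{enumerate}
\item $\Prim C^*_r(\G)=\{I_t:t\in\TT_0\}$;
\item for $t\in\TT_0$ and $\Omega\subset\TT$, we have $I_\Omega\subset I_t$ if and only if $t\preceq\Omega$;
\item every ideal has the form $I_\Omega$, and $I_\Omega\subset I_{\Omega'}$ if and only if $\{t\in\TT:t\preceq\Omega'\}\subset\{t\in\TT:t\preceq\Omega\}$.
\end{enumerate}
\end{thm}

We need to identify the meaning of $\preceq$. The use of approximate Hilbert--Schmidt intertwiners for this purpose is due to Christensen and Neshveyev~\cite{CN2}, who treat finite dimensional representations of entire amenable isotropy groups. We give a proof for subgroups.

\begin{prop}\label{prop:Mackey}
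For $t=(x,H,\sigma)\in\TT$ and $\Omega\subset\TT$, we have $t\preceq\Omega$ if and only if $(I_\Omega)_x\cap C^*(H)\subset\ker\sigma$.
\end{prop}

\bp
Let $\rho$ be an infinite multiple of $\bigoplus_{t'\in\Omega}\Ind t'$, so that $I:=I_\Omega=\ker\rho$. Its space is a direct sum of finite dimensional spaces $V_c$, indexed by the cosets $c$ that define the induced representations. The groupoid permutes these spaces by unitaries, and each $V_c$ carries a conjugate $(y_c,K_c,\tau_c)$ of an element of $\Omega$, where $K_c$ is the stabilizer of $c$. Choose $u_h\in C_c(W_h)$ with $0\le u_h\le1$ and $u_h=1$ near $h$. For $a\in\C H$, put $\tilde a:=\sum_ha(h)u_h$. This element lies in the multiplicative domain of $\vartheta_x$, and $\vartheta_x(\tilde a)=a$.

\smallskip

Assume $I_x\cap C^*(H)\subset\ker\sigma$. Fix a unit vector $v\in V_\sigma$ and extend its vector state to a state $\varphi$ on $C^*_r(\Gxx)$ vanishing on $I_x$. Then $\varphi\circ\vartheta_x$ vanishes on $I$, so it is a limit of vector states of $\rho$ given by unit vectors $\xi_i$. Choose $a_j\in\C H$ such that the vectors $e_j:=\sigma(a_j)v$ form an orthonormal basis, and define $T_ie_j:=\rho(\tilde a_j)\xi_i$.

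If $b$ is in the multiplicative domain of $\vartheta_x$ and $\vartheta_x(b)\in\C H$, then $\|\rho(b)\xi_i\|\to\|\sigma(\vartheta_x(b))v\|$. Hence, for $h\in H$ and $f\in C_c(\Gu)$,
$$
\|T_i\|_2^2\to\dim\sigma,\qquad\|\rho(u_h)T_i-T_i\sigma(h)\|_2\to0,\qquad\|\rho(f)T_i-f(x)T_i\|_2\to0.
$$
Given $U$, $F$ and $\eps$, shrink $U$ so that $u_h=1$ on $W_h\cap s^{-1}(U)$ for $h\in F$, and take $f$ supported in $U$ with $f(x)=1$. For large $i$ the map $T=T_i$ satisfies
$$
\|\rho(f)T-T\|_2^2+\eps^{-2}\sum_{h\in F}\|\rho(u_h)T-T\sigma(h)\|_2^2<\|T\|_2^2.
$$
The same inequality then holds for the components of these maps in some $V_c$. This forces $T_c\ne0$ and $y_c\in U$. If $k\in W_h\cap K_c$, then the component of $\rho(u_h)T$ in $V_c$ is $\tau_c(k)T_c$. So $T_c/\|T_c\|_2$ is the map required for $t\preceq\Omega$.

\smallskip

Conversely, assume $t\preceq\Omega$. Fix a neighbourhood $U_0$ of $x$, a finite set $F_0\subset H$ and $0<\eps<1$. By amenability there is a finite set $D\subset H$ with $|D\cap h^{-1}D|>(1-\eps)|D|$ for $h\in F_0$. If $y$ is sufficiently close to $x$, then for $d,d'\in D$ and $h\in F_0$:
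\begin{enumerate}
\item[-] there is $\gamma_d\in W_d$ with source $y$, and its range is in $U_0$;
\item[-] there is $\gamma_{h,d}\in W_h$ with source $r(\gamma_d)$, and $u_h(\gamma_{h,d})=1$;
\item[-] $\gamma_{h,d}\gamma_d=\gamma_{hd}$ if $hd\in D$, and $\gamma_{d'}^{-1}\gamma_{h,d}\gamma_d\in W_{d'^{-1}hd}$ whenever the product is defined.
\end{enumerate}
Apply $t\preceq\Omega$ with $F=D^{-1}F_0D$ to get $c$, with $y=y_c$ this close to $x$, and $T\colon V_\sigma\to V_c$. Let $m$ be the image of the uniform probability measure on $D$ under $d\mapsto\gamma_dc$. For each $z$ in its support pick $d(z)\in D$ with $\gamma_{d(z)}c=z$, and put
$$
S:=\sum_zm(z)^{1/2}\,\gamma_{d(z)}T\sigma(d(z))^{-1}.
$$
Then $\|S\|_2=1$. For $h\in F_0$ write $hz:=\gamma_{h,d(z)}z$. In the Hilbert--Schmidt inner product we have
$$
\big(\rho(u_h)S\sigma(h)^{-1},S\big)=\sum_zm(z)^{1/2}m(hz)^{1/2}\big(\tau_c(k_z)T\sigma(h_z)^{-1},T\big),
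$$
where $h_z:=d(hz)^{-1}hd(z)\in F$ and $k_z:=\gamma_{d(hz)}^{-1}\gamma_{h,d(z)}\gamma_{d(z)}\in W_{h_z}\cap K_c$. Each inner product on the right has real part at least $1-\eps$. Furthermore, $\sum_z\min\{m(z),m(hz)\}\ge|D\cap h^{-1}D|/|D|$. So the left hand side has real part at least $(1-\eps)^2$.

In this way we get maps $S_n$ with $\|S_n\|_2=1$ and $\|\rho(u_h)S_n-S_n\sigma(h)\|_2\to0$ for all $h\in H$, whose ranges lie over neighbourhoods shrinking to $x$. Passing to a subsequence, we may assume that $S_n^*S_n$ converges to a density matrix $A$ and that the states $\Tr(S_n^*\rho(\cdot)S_n)$ converge. Their limit vanishes on $I$ and restricts to $\ev_x$, so it equals $\varphi\circ\vartheta_x$ for a state $\varphi$ vanishing on $I_x$. On $C^*(H)$ we have $\varphi=\Tr(A\sigma(\cdot))$. Hence $\sigma(I_x\cap C^*(H))$ is a proper ideal of a full matrix algebra, so it is zero.
\ep

\bp[Proof of Theorem~\ref{thm:lattice}]
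By Theorems~\ref{thm:amenable} and~\ref{thm:solvable} and Lemma~\ref{lem:transitive}, every primitive ideal equals $I_t$ for some $t\in\TT_0$. By the same lemma, each such $I_t$ is induced from a primitive ideal of $C^*_r(\Gxx)$ and is therefore primitive. This proves (1).

For $t\in\TT_0$, by~\eqref{eq:fiber} and the definition of a type, $I_\Omega\subset I_t$ if and only if $(I_\Omega)_x\cap C^*(H)\subset\ker\sigma$. So (2) follows from Proposition~\ref{prop:Mackey}.

The first assertion of (3) follows from (1), and the ``only if'' part from Proposition~\ref{prop:Mackey}. For the ``if'' part, (1) and (2) show that every primitive ideal containing $I_{\Omega'}$ contains $I_\Omega$.
\ep

\begin{remark}
The types themselves can be recognized from the relation $\preceq$. Apply the theorem and Proposition~\ref{prop:Mackey} to the exact group $\Gxx$ in place of $\G$. They show that a pair $t=(H,\sigma)$ is a type if and only if $t'\preceq\{t\}$ and $t\preceq\Omega$ always imply $t'\preceq\Omega$. A primitive ideal can have many types: by (2), two elements $t,t'\in\TT_0$ give the same ideal exactly when $t\preceq\{t'\}$ and $t'\preceq\{t\}$.\ee
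\end{remark}

\bigskip

\section{The role of the assumptions}\label{sec:examples}

Theorem~\ref{thm:solvable} does not extend to all solvable groups.

\begin{example}
Let $\tau$ be a two-dimensional irreducible representation of the solvable group $F=\operatorname{SL}_2(\mathbb F_3)$. Let $\Gamma=\bigoplus_{i\in\mathbb N}F_i$ be the direct sum of copies of $F$, and $\pi$ an infinite tensor product of copies of $\tau$. Suppose $\pi\sim\Ind^\Gamma_H\sigma$. Then $\Ind^{F_i}_{H\cap F_i}(\sigma|_{H\cap F_i})$ is a multiple of $\tau$. If $F_i\not\subset H$, then some irreducible representation of a maximal subgroup of $F$ induces a multiple of $\tau$. Maximal subgroups do not act by scalars in $\tau$, so the multiplicity is one. This is impossible, as $F$ has no subgroup of index two. Hence $H=\Gamma$ and $\sigma$ is infinite dimensional.\ee
\end{example}

Property (S) cannot be dropped from Theorem~\ref{thm:C} either.

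\begin{example}
Colour the edges of the trivalent tree so that each of three colours occurs once at every vertex. Let $\Gamma$ be the group of automorphisms that preserve the bipartition and permute the colours evenly at all but finitely many vertices. This is one of the groups of Le Boudec~\cite{LB}. It is countable, acts transitively on the set $E$ of edges and has locally finite vertex stabilizers. So it is exact, being an amalgam of amenable groups, and its representation $\pi$ on $\ell^2(E)$ is tempered. Let $I:=\ker\pi$ and let $J\supset I$ be the preimage of the compact operators. We will show that $I\ne J$, although $I\cap C^*(H)=J\cap C^*(H)$ for all amenable $H$. A primitive ideal containing $I$ but not $J$ then has no type with amenable subgroup.

An amenable subgroup $H$ preserves a vertex, an end or a line. In the first two cases orient the edges away from the vertex or end. The isometry sending $\delta_e$ to the normalized sum over the two successors of $e$ commutes with $H$. Its powers tend weakly to zero, so it commutes with no nonzero compact operator. If $H$ preserves a line and fixes no vertex, the same argument applies to the edges off the line, while on the edges of the line $H$ acts freely through an infinite quotient. In all cases $\pi(C^*(H))$ contains no nonzero compact operators.

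Fix an edge $e_0$ and consider the Steinberg vector $\xi\in\ell^2(E)$, $\xi(e):=(-1/2)^{d(e,e_0)}$. If $I=J$, its vector state on $\pi(C^*_r(\Gamma))$ extends to a state $\psi$ on $B(\ell^2(E))$ that vanishes on the compact operators. Let $v$ be an endpoint of $e_0$, and let $P_0,P_1,P_2$ be the projections onto the three branches at $v$, with $e_0$ in branch $0$. The group $\Gamma$ contains a rotation $s$ of order three about $v$ with $sP_is^{-1}=P_{i+1}$. It also contains the automorphism $g$ that acts on the three branches as $\mathrm{id}$, $s$ and $s^{-1}$, respectively. We have $g\xi=\xi$ and $(1+s+s^2)\xi=0$, so the GNS-vector $\zeta$ of $\psi$ satisfies the same equations. Then
$$
P_2\zeta=gP_1\zeta=sP_1\zeta\quad\text{and}\quad P_0\zeta=-sP_2\zeta-s^2P_1\zeta=-2s^2P_1\zeta,
$$
whence $\psi(P_0)=2/3$. Likewise $\psi(P_0')=2/3$ for the corresponding projection at the other endpoint of $e_0$. But $P_0+P_0'-1$ has rank one, which is a contradiction.\ee
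\end{example}

This example rules out types, but it does not rule out induction. We have not been able to settle the following.

\begin{question}
Is every primitive ideal in the reduced C$^*$-algebra of a countable exact group induced from an amenable subgroup?
\end{question}

\bigskip

\end{document}
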